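\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\kbar}{\overline{k}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trop}{trop}

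\title{Algebraic cycles on Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kummer variety of a very general abelian variety of dimension $g$ violates the integral Hodge conjecture in every codimension from $2$ to $g-1$. The same holds for explicit Kummer varieties over $\QQ$. We write down non-algebraic classes and, for a very general principal polarization, determine all algebraic classes of codimension two. This answers two questions of Diaz. We also show that on a very general Jacobian of genus at least three no symmetric curve has an odd multiple of the minimal class. As a consequence, the geometrically rational conic bundles of Benoist and Wittenberg are, for a very general quartic discriminant, not stably rational over $\CC(\!(t)\!)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $g\ge2$. Blowing up the points of $A[2]$ and dividing by $-1$ produces a smooth projective variety $X$, the Kummer variety of $A$. It contains an exceptional divisor $D_v\simeq\PP^{g-1}$ for each $v\in A[2]$. For $g=2$ it is classical that the sum of the $D_v$ over a subset of $A[2]$ is divisible by two in cohomology exactly when the characteristic function of the subset is affine linear (see~\cite{Nikulin}). The halves are algebraic by the Lefschetz theorem on $(1,1)$-classes. For larger $g$, many sums of linear subspaces of the $D_v$ are divisible by two as well. Their halves are integral Hodge classes, and one asks which of them are algebraic.

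Diaz~\cite{Diaz} proved, using unramified cohomology, that the integral Hodge conjecture fails for $X$ when $A$ is a threefold over a number field with good ordinary reduction at a prime above two. He left two questions open. The first is to find the classes that are responsible \cite[\S3]{Diaz}. The second is whether the conjecture also fails in codimension two for $g>3$, where his argument depends on unproved conjectures about cycles on abelian varieties \cite[\S4]{Diaz}.

We answer both questions and treat all codimensions at once. The same method gives an obstruction to algebraicity on quadratic twists of Jacobians. In the last section we apply it to stable rationality over a non-closed field.

\subsection{Non-algebraic classes}

From now on $g\ge3$. Let $1\le c\le g-1$ and $\alpha\in\HH^{2c}(X,\ZZ)$. The restriction of $\alpha$ to $D_v$ is $m_\alpha(v)h^c$, where $h$ is the hyperplane class and $m_\alpha(v)$ is an integer. We call
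\[
  \mu_\alpha\colon A[2]\to\FF_2,\qquad v\mapsto m_\alpha(v)\bmod 2
\]
the \emph{parity} of $\alpha$. Like any function on an affine space over $\FF_2$, it is a polynomial and has a degree.

\begin{definition}
A \emph{place} is an embedding of $\CC$ into a complete, algebraically closed, non-archimedean field $K$ of residue characteristic different from two. Suppose that $A$ is totally degenerate at a place, so that $A_K^\an=T^\an/\Lambda$ for a torus $T$ and a lattice $\Lambda$. Then the image of $T[2]$ in $A[2]$ is called a \emph{toric subgroup}.
\end{definition}

A toric subgroup has order $2^g$. All of our results come from the following one, proved in Section~\ref{sec:toric}.

\begin{theorem}\label{thm:degree}
Let $L\subset A[2]$ be a toric subgroup and let $1\le c\le g-1$. If $\alpha\in\HH^{2c}(X,\ZZ)$ is algebraic, then $\mu_\alpha$ has degree at most $c$ on every coset of $L$.
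\end{theorem}

In contrast, every function of degree less than $2c$ is the parity of a Hodge class. To state the consequence, choose in each $D_v$ a linear subspace $\Pi_v$ of codimension $c$ in $X$.

\begin{theorem}\label{thm:failure}
If $A[2]$ contains a toric subgroup $L$, then the integral Hodge conjecture fails for $X$ in every codimension $c$ with $2\le c\le g-1$. More precisely, let $P\subset A[2]$ be a subgroup of index $2^{c+1}$ with $P+L=A[2]$. Then
\[
  \frac12\sum_{v\in P}[\Pi_v]
\]
is an integral Hodge class that is not algebraic.
\end{theorem}

\begin{corollary}\label{cor:failure}
The integral Hodge conjecture fails for $X$ in all codimensions $2\le c\le g-1$ if $A$ is very general with a polarization of any given type. The same is true for $A=E^g$, where $E$ is the elliptic curve $y^2=x(x-1)(x-3)$.
\end{corollary}

The conjecture holds in codimensions $0$, $1$ and $g$, so the range of $c$ cannot be enlarged.

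\subsection{Codimension two}

Let $\theta\in\HH^2(A,\ZZ)$ be a principal polarization. The Weil pairing makes $A[2]$ a symplectic space, in which toric subgroups are Lagrangian. We say that $(A,\theta)$ has \emph{enough degenerations} if every Lagrangian subgroup is toric. Very general principally polarized abelian varieties and Jacobians of very general curves have enough degenerations. So do the Jacobians of many plane quartics over $\QQ$, see Section~\ref{sec:enough}.

We write $Z^{2c}(X)$ for the group of integral Hodge classes of degree $2c$ modulo algebraic classes.

\begin{theorem}\label{thm:codim2}
Let $(A,\theta)$ be a very general principally polarized abelian variety, the Jacobian of a very general curve, or any principally polarized threefold with enough degenerations. Then the group of algebraic classes in $\HH^4(X,\ZZ)$ is generated by products of two divisor classes, and
\[
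  Z^4(X)\simeq(\ZZ/2)^{\binom{2g}{3}-2g+1}.
\]
\end{theorem}

For $g=3,4,5$ the exponent is $15,49,111$. For $g=3$ the theorem also gives $\HH^3_{\mathrm{nr}}(X,\ZZ/2)\simeq(\ZZ/2)^{15}$, see Corollary~\ref{cor:unramified}.

\begin{remark}
For $3\le c\le g-1$ we show that $Z^{2c}(X)$ is non-zero, but we do not compute it.
\end{remark}

\subsection{Symmetric cycles and quadratic twists}

The summand $1$ in the exponent above comes from the minimal class $\theta^2/2$. A cycle on $A$ is \emph{symmetric} if it is invariant under $-1$. Let $A^t$ be the quadratic twist of the constant abelian variety $A$ over $\CC(\!(t)\!)$ by the extension $\CC(\!(\sqrt t)\!)$.

\begin{theorem}\label{thm:even}
Suppose $(A,\theta)$ has enough degenerations and $2\le c\le g-1$. Let $Z$ be a symmetric cycle on $A$, or a cycle on $A^t$ defined over $\CC(\!(t)\!)$. If the geometric cohomology class of $Z$ is $n\,\theta^c/c!$ with $n\in\ZZ$, then $n$ is even.
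\end{theorem}

On a Jacobian, $\theta^c/c!$ is the class of the subvariety $W_{g-c}$, which can be chosen symmetric if the curve is hyperelliptic. For a non-hyperelliptic curve, a non-trivial quadratic twist of the polarized Jacobian is not a Jacobian~\cite{SerreApp}. In genus three this is known as Serre's obstruction. Theorem~\ref{thm:even} shows that twisting can also destroy the algebraicity of the minimal class over the ground field.

\subsection{Conic bundles}

Benoist and Wittenberg~\cite{BW} used twisted Jacobians to show that the threefold $r^2-as^2=x^4+y^4+1$ is not rational over a field of characteristic not two in which $a$ is not a square. Their argument is of Clemens--Griffiths type and does not address stable rationality. In Section~\ref{sec:twists} we prove the following.

\begin{theorem}\label{thm:conic}
Let $F\in\CC[x,y,z]$ define a smooth plane quartic whose Jacobian has enough degenerations. Then the threefold
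\[
  r^2-ts^2=F(x,y,1)
\]
is unirational over $\CC(\!(t)\!)$ and rational over $\CC(\!(\sqrt t)\!)$, but it is not retract rational over $\CC(\!(t)\!)$. In particular, it is not stably rational over $\CC(\!(t)\!)$.
\end{theorem}

The theorem applies to a very general $F$. It also applies to suitable $F$ with rational coefficients, which gives threefolds that are not stably rational over $\QQ(t)$.

\subsection{Review of literature}

The integral homology of $X$ was computed by Spanier~\cite{Spanier}, who showed that it is torsion free. Proposition~\ref{prop:lattice} is a form of his computation that keeps track of parities.

The integral Hodge conjecture holds for abelian threefolds by Grabowski~\cite{Grabowski}, and for threefolds of Kodaira dimension zero with a non-zero canonical form by Totaro~\cite{Totaro}. Benoist and Ottem~\cite{BO} disproved it for the product of an Enriques surface and a very general elliptic curve, by degenerating the elliptic curve to a nodal one. See also Colliot-Th\'el\`ene~\cite{CT}. We follow them in drawing a constraint modulo two from a multiplicative degeneration. Diaz's argument is different: it combines the $2$-adic method of Bloch and Esnault~\cite{BE} with the work of Colliot-Th\'el\`ene and Voisin~\cite{CTV}.

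Engel, de Gaay Fortman and Schreieder~\cite{EGFS} proved that on a very general principally polarized abelian variety of dimension at least four, every cycle of codimension $2\le c\le g-1$ has an even multiple of the minimal class. For those varieties Theorem~\ref{thm:even} follows from their result. It is new for Jacobians, and so in dimension three. Zharkov~\cite{Zharkov} used a totally degenerate fiber to compare a genus three curve with its negative. The parity count in Section~\ref{sec:involutions} is the branched version of a fact from tropical geometry, that the dilation locus of an unramified double cover is a cycle (see Jensen and Len~\cite{JL}).

The passage from a decomposition of the diagonal to the minimal class of the intermediate Jacobian is due to Voisin~\cite{Voisin}. In Section~\ref{sec:diagonal} we repeat her argument in order to follow the fields of definition.

\section{Background and notation}

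We keep $A$, $X$ and $D_v$ as in the introduction and fix the following notation:
\begin{itemize}
  \item $V$ : the $\FF_2$-vector space $A[2]$, so that $\HH^j(A,\FF_2)=\bigwedge^jV^\vee$,
  \item $\pi\colon\tilde A\to X$ : the quotient map from the blow-up of $A$ along $V$, which is a double cover branched along $\sum_vD_v$,
  \item $U$ : the open set $(A\setminus V)/\langle-1\rangle$ of $X$,
  \item $z_\alpha$ : for $\alpha\in\HH^{2c}(X,\ZZ)$ with $c\le g-1$, the pullback of $\alpha$ to $\HH^{2c}(A\setminus V,\ZZ)=\HH^{2c}(A,\ZZ)$,
  \item $R_d$ : the space of functions $V\to\FF_2$ of degree at most $d$,
  \item $Y^\an$ : the Berkovich space of a variety $Y$ over a complete non-archimedean field.
\end{itemize}

\subsection{Functions on two-torsion}\label{sec:functions}

A function $\FF_2^n\to\FF_2$ is in a unique way a sum of squarefree monomials in the coordinates. The sum of its values is the coefficient of the monomial of degree $n$. It follows that $f$ has degree at most $d$ if and only if $\sum_vf(v)f'(v)=0$ for all $f'$ of degree at most $n-d-1$.

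Multiplication of linear forms gives an isomorphism $\bigwedge^dV^\vee\simeq R_d/R_{d-1}$, compatible with restriction to subspaces. We refer to the image of $f\in R_d$ in $\bigwedge^dV^\vee$ as the \emph{part of degree $d$} of $f$.

\subsection{Cohomology of the Kummer variety}

\begin{proposition}\label{prop:lattice}
Let $1\le c\le g-1$. The map $\alpha\mapsto(z_\alpha,m_\alpha)$ identifies $\HH^{2c}(X,\ZZ)$ with the group of pairs $(z,m)\in\HH^{2c}(A,\ZZ)\times\ZZ^V$ such that $m\bmod2$ lies in $R_{2c}$ and its part of degree $2c$ is $z\bmod 2$. The class $\alpha$ is a Hodge class if and only if $z_\alpha$ is one.
\end{proposition}

\begin{proof}
Write $A=\RR^{2g}/\ZZ^{2g}$ and $G=\{\pm1\}$. The equivariant cohomology $\HH^*_G(A)$ is the cohomology of the group $\ZZ^{2g}\rtimes G$. Let $\ZZ^-$ be the sign representation of $G$ and let $\epsilon$ generate $\HH^1(G,\ZZ^-)\simeq\ZZ/2$. The cocycle $(\lambda,\pm1)\mapsto\lambda_i$ defines a class $\xi_i\in\HH^1_G(A,\ZZ^-)$. The stabilizer of $\lambda/2$ is generated by $(\lambda,-1)$. Hence $\xi_i$ restricts at a fixed point $v\in V$ to $\ell_i(v)\epsilon$, where $\ell_1,\dots,\ell_{2g}$ are the coordinates on $V$.

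Consider the spectral sequence $\HH^p(G,\HH^j(A,\ZZ))\Rightarrow\HH_G^{p+j}(A,\ZZ)$. Since $-1$ acts on $\HH^j(A,\ZZ)$ by $(-1)^j$, the terms with $p+j$ odd vanish, and the sequence degenerates. The other terms are generated by the products $\epsilon^p\xi_I$, where $\xi_I=\prod_{i\in I}\xi_i$ and $|I|=j$. Therefore
\begin{equation}\label{eq:equivariant}
  \HH^{2c}_G(A,\ZZ)=\bigoplus_{|I|=2c}\ZZ\,\xi_I\ \oplus\bigoplus_{|I|<2c}(\ZZ/2)\,\epsilon^{2c-|I|}\xi_I .
\end{equation}
Restriction to the fixed points takes values in $\HH^{2c}_G(V,\ZZ)=\FF_2^V$ and sends the generator with index $I$ to the monomial $\prod_{i\in I}\ell_i$. Thus \eqref{eq:equivariant} is the group of pairs $(z,\mu)\in\HH^{2c}(A,\ZZ)\times R_{2c}$ such that the part of degree $2c$ of $\mu$ is $z\bmod2$. As $V$ has real codimension $2g$ and $2c\le2g-2$, this group is also $\HH^{2c}(U,\ZZ)$.

The normal bundle of $D_v$ is $\mathcal O(-2)$ and the boundary of a tubular neighborhood is $\RR\PP^{2g-1}$. We have $\HH^{2c-1}(\RR\PP^{2g-1},\ZZ)=0$, while $\HH^{2c}(\RR\PP^{2g-1},\ZZ)=\ZZ/2$ is generated by the image of $h^c$ and also by that of $\epsilon^{2c}$. The Mayer--Vietoris sequence now shows that $\HH^{2c}(X,\ZZ)$ is the fiber product of $\HH^{2c}(U,\ZZ)$ and $\ZZ^V$ over $\FF_2^V$. This is the first assertion.

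In particular $\pi^*$ is injective on $\HH^{2c}(X,\ZZ)$. The class $\pi^*\alpha$ differs from the pullback of $z_\alpha$ by a combination of linear subspaces of the exceptional divisors, which gives the second assertion.
\end{proof}

We will write classes on $X$ as pairs $(z,m)$. Both entries are defined by restriction, so
\begin{equation}\label{eq:product}
  (z,m)\cdot(z',m')=(zz',mm')
\end{equation}
as long as the product has codimension at most $g-1$. If $\delta_v$ is the characteristic function of the point $v$, then $[\Pi_v]=(0,-2\delta_v)$. In particular $[D_v]=(0,-2\delta_v)$ in codimension one.

\begin{corollary}\label{cor:affine}
Every function in $R_1$ is the parity of a divisor class $\beta$ on $X$ with $z_\beta=0$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:lattice} with $c=1$ and $z=0$, and then the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

\subsection{Toric subgroups}\label{sec:enough}

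Let $\CC\to K$ be a place. If $A_K$ has purely toric semistable reduction, then $A_K^\an=T^\an/\Lambda$ with $T=\mathbb G_m^g$, and the valuations of the coordinates embed $\Lambda$ as a lattice in $\RR^g$. They induce a continuous map
\[
  \trop\colon A_K^\an\to\Sigma=\RR^g/\Lambda
\]
that commutes with $-1$ and is a homomorphism on $K$-points (see~\cite{BL} and \cite[\S6.5]{Berkovich}). Since $T(K)$ is divisible, the toric subgroup $L$ sits in an exact sequence
\begin{equation}\label{eq:trop}
  0\longrightarrow L\longrightarrow V\xrightarrow{\ \trop\ }\Sigma[2]\longrightarrow0 .
\end{equation}
If $A$ is principally polarized, then $L$ is Lagrangian by Grothendieck's orthogonality theorem \cite[Expos\'e~IX, 2.4]{SGA7}.

\begin{lemma}\label{lem:enough}
Suppose $(A,\theta)$ is defined over a subfield $k\subset\CC$ such that $\Gal(\kbar/k)$ surjects onto $\Sp(V)$. If $A$ has purely toric reduction at a discrete valuation of $k$ of residue characteristic not two, then $(A,\theta)$ has enough degenerations.
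\end{lemma}

\begin{proof}
Extend the absolute value of $k$ to $\CC$ and complete. This gives a place at which $A$ is totally degenerate, and so a toric subgroup $L$. Composing the place with an automorphism of $\CC$ over $k$ replaces $L$ by a Galois conjugate, and all conjugates arise. The group $\Sp(V)$ acts transitively on Lagrangian subgroups.
\end{proof}

\begin{proposition}\label{prop:enough}
The following have enough degenerations:
\begin{enumerate}
  \item a very general principally polarized abelian variety,
  \item the Jacobian of a very general curve,
  \item the Jacobian of the quartic $xyz(x+y+z)+3G(x,y,z)=0$, for all quartic forms $G$ with integer coefficients outside a thin set.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first two cases we may take for $k$ the function field over $\overline\QQ$ of the moduli space with level three structure. The mapping class group surjects onto $\Sp_{2g}(\ZZ)$, and the congruence subgroup of level three surjects onto $\Sp_{2g}(\FF_2)$. So the Galois condition holds. The compactifications of \cite{FC} and \cite{DM} contain points where the limiting semi-abelian variety is a torus, and we take a divisorial valuation centered at such a point.

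In the third case $k=\QQ$. The monodromy group of the two-torsion in the family of all smooth quartics is $\Sp_6(\FF_2)$, see~\cite{Harris}. By Hilbert's irreducibility theorem, for $G$ outside a thin set the curve is smooth and the Galois condition holds. The reduction modulo three is a union of four lines in general position. This is a stable curve with rational components, so the Jacobian has purely toric reduction.
\end{proof}

A thin set has density zero, so the third case covers almost all $G$.

\section{Parities along a toric subgroup}\label{sec:toric}

In this section we prove Theorems~\ref{thm:degree} and~\ref{thm:failure}. We fix a place $\CC\to K$ at which $A$ is totally degenerate, and write $L$ for its toric subgroup.

\subsection{Strategy of proof}

By intersecting with the divisors of Corollary~\ref{cor:affine} we reduce to the case of a curve on $X$. Its preimage in $\tilde A$ is a curve $Y$ with an involution, and the parity counts the fixed points of the involution above each $v\in V$. In $Y^\an$ these points are joined by arcs of fixed points. The map $\trop$ sends all fixed points into the finite set $\Sigma[2]$, so it is constant on these arcs. This forces each coset of $L$ to receive an even number of fixed points.

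\subsection{Curves with an involution}\label{sec:involutions}

\begin{proposition}\label{prop:involution}
Let $Y$ be a smooth projective connected curve over $K$ with an involution $\iota\neq\mathrm{id}$. Let $\varphi\colon Y\to A_K$ satisfy $\varphi\circ\iota=-\varphi$. Then for every coset of $L$ in $V$, the number of fixed points of $\iota$ in $Y(K)$ that $\varphi$ maps into this coset is even.
\end{proposition}

\begin{proof}
Let $\rho=\trop\circ\varphi^\an\colon Y^\an\to\Sigma$. By \eqref{eq:trop} we must show that for each $s\in\Sigma[2]$ the number $N_s$ of fixed points $y\in Y(K)$ with $\rho(y)=s$ is even.

Since $\rho\circ\iota=-\rho$, the map $\rho$ sends every fixed point of $\iota$ in $Y^\an$ into $\Sigma[2]$. A continuous involution of a closed interval that fixes the endpoints is the identity. We conclude:
\begin{equation}\label{eq:arc}
  \text{$\rho$ is constant on every $\iota$-stable arc in $Y^\an$ whose endpoints are fixed.}
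\end{equation}

We use the dictionary between semistable models and skeleta, for which we refer to~\cite{BPR}. Choose a finite $\iota$-stable subset of $Y(K)$ that contains the fixed points and has at least three elements. The stable model of the resulting marked curve is $\iota$-equivariant. Subdivide each edge of its dual graph at the midpoint. We obtain an equivariant semistable model $\mathcal Y$ over the valuation ring $K^\circ$, whose special fiber has smooth components. All fixed points in $Y(K)$ specialize to smooth points of the special fiber.

As two is invertible in $K^\circ$, the fixed scheme of $\iota$ in the smooth locus of $\mathcal Y$ is smooth over $K^\circ$ \cite[Proposition~3.4]{Edixhoven}. Its generic fiber is finite, so it is \'etale. By Hensel's lemma, specialization is a bijection from the fixed points in $Y(K)$ to the smooth fixed points of the special fiber. In particular, $\iota$ does not act as the identity on any component.

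Let $Y_i$ be an $\iota$-stable component of the special fiber and let $\eta_i\in Y^\an$ be the point that specializes to its generic point. Then $\eta_i$ is fixed by $\iota$. By the Riemann--Hurwitz formula, $\iota$ has an even number of fixed points on $Y_i$. Such a fixed point $p$ is of one of two kinds.

If $p$ is a smooth point of the special fiber, then the points specializing to $p$ form an $\iota$-stable open disc. The disc contains exactly one fixed point $y\in Y(K)$, and its closure contains exactly one arc from $y$ to $\eta_i$. This arc is $\iota$-stable, so $\rho(y)=\rho(\eta_i)$ by \eqref{eq:arc}.

If $p$ is a node, then it lies on exactly one other component $Y_j$, which must be $\iota$-stable too. The points specializing to $p$ form an $\iota$-stable open annulus. The closure of its skeleton is an $\iota$-stable arc from $\eta_i$ to $\eta_j$, so $\rho(\eta_i)=\rho(\eta_j)$ by \eqref{eq:arc}.

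Now add up the numbers of fixed points on all $\iota$-stable components $Y_i$ with $\rho(\eta_i)=s$. The total is even, and every node that occurs is counted twice. A smooth fixed point lies on a unique component, which is $\iota$-stable, so the smooth points contribute exactly $N_s$. Hence $N_s$ is even.
\end{proof}

\subsection{Curves on the Kummer variety}

\begin{lemma}\label{lem:curves}
Let $\Gamma$ be a one-cycle on $X$ and let $M$ be a coset of $L$. Then $\sum_{v\in M}\Gamma\cdot D_v$ is even.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is an irreducible curve. If $\Gamma$ lies in some $D_v$, then all its intersection numbers with the exceptional divisors are even, because these divisors are disjoint and have normal bundle $\mathcal O(-2)$.

Otherwise let $\Gamma'$ be the normalization of $\Gamma$ and let $Y$ be the normalization of $\Gamma'\times_X\tilde A$. The double cover $Y\to\Gamma'$ is branched exactly at the points where the pullback of $\sum_vD_v$ has odd order. Let $\iota$ be its involution and let $\varphi\colon Y\to A$ be the natural map, so that $\varphi\circ\iota=-\varphi$. Then $\Gamma\cdot D_v$ is congruent modulo two to the number of fixed points of $\iota$ above $v$. If $Y$ is disconnected there are no fixed points. If $Y$ is connected, we extend scalars to $K$ and apply Proposition~\ref{prop:involution}.
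\end{proof}

\subsection{Arbitrary codimension}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $M$ be a coset of $L$, put $e=g-1-c$, and let $a_1,\dots,a_e\in R_1$. By Corollary~\ref{cor:affine} there are divisor classes $\beta_i$ with parity $a_i$. The product $\gamma=\alpha\beta_1\cdots\beta_e$ is the class of a one-cycle, and $m_\gamma(v)=\gamma\cdot D_v$. By \eqref{eq:product} and Lemma~\ref{lem:curves},
\[
  \sum_{v\in M}\mu_\alpha(v)\,a_1(v)\cdots a_e(v)=0 .
\]
The products $a_1\cdots a_e$ span the functions of degree at most $e$ on $M$, and $M$ has dimension $g$. By Section~\ref{sec:functions}, the degree of $\mu_\alpha$ on $M$ is at most $g-1-e=c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
A subgroup $P$ as in the statement exists because $c+1\le g=\dim L$. Its characteristic function $1_P$ has degree $c+1$ modulo two, and $c+1<2c$. By Proposition~\ref{prop:lattice} the pair $\alpha=(0,-1_P)$ is an integral Hodge class of codimension $c$, and $2\alpha=\sum_{v\in P}[\Pi_v]$. As $P+L=V$, the subspace $P\cap L$ has codimension $c+1$ in $L$. So $\mu_\alpha$ has degree $c+1$ on $L$, and $\alpha$ is not algebraic by Theorem~\ref{thm:degree}.
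\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:failure}]
The curve $E$ has multiplicative reduction at three, so Theorem~\ref{thm:failure} applies to $E^g$.

The variety $E^g$ has a product polarization of every type. Take a connected fine moduli space for the given type, with a level structure that trivializes the two-torsion. The class of Theorem~\ref{thm:failure} on the Kummer variety of $E^g$ extends to a Hodge class on every member of the family of Kummer varieties. The locus where it is algebraic is a countable union of closed subvarieties. This locus misses a point, so it misses the very general point.
\end{proof}

\section{Principal polarizations}\label{sec:principal}

Throughout this section $(A,\theta)$ has enough degenerations. Choose a symplectic basis $e_1,f_1,\dots,e_g,f_g$ of $\HH_1(A,\ZZ)$. We use the same letters for the induced basis of $V$, and write $x_1,y_1,\dots,x_g,y_g$ for the dual coordinates. Modulo two we have
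\[
  \frac{\theta^c}{c!}=\sum_{|I|=c}\ \bigwedge_{i\in I}(x_i\wedge y_i).
\]
We put $q=\sum_ix_iy_i\in R_2$.

\subsection{Two lemmas on symplectic spaces}

The dual of a symplectic space is symplectic, so it makes sense to speak of orthogonal linear forms.

\begin{lemma}\label{lem:span}
Let $W$ be a symplectic space over $\FF_2$ of dimension at least six, with symplectic coordinates $x_i,y_i$. Then the function $x_2y_2$ is a sum of characteristic functions of cosets of Lagrangian subspaces.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the span of these characteristic functions. Pairwise orthogonal linear forms vanish on a common Lagrangian subspace, so any polynomial in them lies in $\mathcal S$. Hence $\mathcal S$ contains
\[
  \phi_1=x_1(x_2y_2+x_3y_3)=x_1(x_2+x_3)(y_2+y_3)+x_1x_2y_3+x_1x_3y_2 .
\]
This holds in every system of symplectic coordinates. We apply it after exchanging the indices $1$ and $2$, and again after replacing $(x_1,y_1,x_2,y_2)$ by $(x_1+x_2,\,y_1,\,x_2,\,y_1+y_2)$. We find that $\mathcal S$ contains
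\[
  \phi_2=x_2(x_1y_1+x_3y_3)\qquad\text{and}\qquad\phi_3=(x_1+x_2)(x_2y_1+x_2y_2+x_3y_3).
\]
Since $x_2^2=x_2$ as functions, $\phi_1+\phi_2+\phi_3=x_2y_1+x_2y_2$. Finally $x_2y_1\in\mathcal S$, because $x_2$ and $y_1$ are orthogonal.
\end{proof}

\begin{lemma}\label{lem:cubic}
If $\tau\in\bigwedge^3V^\vee$ vanishes on every Lagrangian subspace, then $\tau=\ell\wedge\theta$ for a unique $\ell\in V^\vee$.
\end{lemma}

\begin{proof}
Three basis vectors with distinct indices are pairwise orthogonal, so $\tau$ vanishes on them. Therefore $\tau=\sum_i\ell_i\wedge x_i\wedge y_i$ for certain linear forms $\ell_i$. Let $i,j,k$ be distinct and let $w\in\langle e_k,f_k\rangle$. The vectors $w$, $e_i+e_j$, $f_i+f_j$ are pairwise orthogonal, and the value of $\tau$ on them is $\ell_i(w)+\ell_j(w)$. Thus the forms $\ell_i$ with $i\ne k$ agree on $\langle e_k,f_k\rangle$. Let $\ell$ be the linear form with these restrictions. Then $\ell-\ell_i\in\langle x_i,y_i\rangle$ for every $i$, and so $\tau=\ell\wedge\theta$. Uniqueness follows from $\ell(w)=\tau(w,e_i,f_i)$.
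\end{proof}

\subsection{Minimal classes}

\begin{proposition}\label{prop:even}
Let $2\le c\le g-1$ and let $\alpha\in\HH^{2c}(X,\ZZ)$ be algebraic with $z_\alpha=n\,\theta^c/c!$. Then $n$ is even.
\end{proposition}

\begin{proof}
Let $W\subset V$ be spanned by the $e_i,f_i$ with $i\le c+1$. A coset of a Lagrangian subspace of $W$ has dimension $c+1$ and lies in a coset of a Lagrangian subspace of $V$. By Theorem~\ref{thm:degree}, $\mu_\alpha$ has degree at most $c$ on it, so the values of $\mu_\alpha$ on it sum to zero. Since $\dim W\ge6$, Lemma~\ref{lem:span} gives
\[
  \sum_{v\in W}\mu_\alpha(v)\,x_2(v)\,y_2(v)=0 .
\]
As $\mu_\alpha$ has degree at most $2c$, the left hand side is the coefficient in $\mu_\alpha$ of the monomial $\prod_{i\le c+1,\,i\ne2}x_iy_i$. By Proposition~\ref{prop:lattice} this coefficient is $n\bmod 2$.
\end{proof}

\subsection{Classes of codimension two}

\begin{lemma}\label{lem:hodge}
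In each case of Theorem~\ref{thm:codim2}, the integral Hodge classes in $\HH^4(A,\ZZ)$ are the integer multiples of $\theta^2/2$.
\end{lemma}

\begin{proof}
The class $\theta^2/2$ is indivisible, so it suffices to show that the Hodge classes have rank one. In the two very general cases this is well known, and follows from the monodromy group being $\Sp_{2g}(\ZZ)$.

Let $g=3$. By Proposition~\ref{prop:lattice}, every $z\in\NS(A)$ equals $z_\beta$ for a divisor class $\beta$ on $X$. Theorem~\ref{thm:degree} with $c=1$ shows that the alternating form $z\bmod2$ vanishes on all Lagrangian subspaces. Evaluating it on pairs of basis vectors with distinct indices and on the pairs $(e_i+e_j,f_i+f_j)$, we see that it is $0$ or $\theta$. As $\NS(A)$ is saturated in $\HH^2(A,\ZZ)$, it has rank one. We conclude by the hard Lefschetz theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim2}]
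By Proposition~\ref{prop:enough}, $(A,\theta)$ has enough degenerations in all three cases. Consider the subgroups $\mathcal D\subset\mathcal A\subset\mathcal H$ of $\HH^4(X,\ZZ)$, where $\mathcal D$ is generated by products of two divisor classes, $\mathcal A$ consists of the algebraic classes and $\mathcal H$ of the Hodge classes. By Proposition~\ref{prop:lattice} and Lemma~\ref{lem:hodge}, the parities of the elements of $\mathcal H$ form a space $R$ that contains $R_3$ with codimension one. The kernel $\mathcal N$ of $\mathcal H\to R$ is generated by $(\theta^2,0)$ and the classes $(0,2\delta_v)$.

There is a divisor class $\beta_q$ with $z_{\beta_q}=\theta$ and parity $q$. For $a\in R_1$ let $\beta_a$ be a divisor class as in Corollary~\ref{cor:affine}, where we take $\beta_1=(0,1)$. Products of these classes show that the parities of $\mathcal D$ contain $R_2+qR_1$.

We claim that $\mathcal N\subset\mathcal D$. Indeed, $\beta_1\cdot[D_v]=(0,-2\delta_v)$. Moreover $\beta_q^2-\sum_i\beta_{x_i}\beta_{y_i}$ has the form $(\theta^2,m)$, where $m\equiv q^2-q=0$ modulo two. The claim follows.

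Now let $\alpha\in\mathcal A$. By Proposition~\ref{prop:even}, $z_\alpha$ is an even multiple of $\theta^2/2$, so $\mu_\alpha\in R_3$. By Theorem~\ref{thm:degree} its part of degree three vanishes on every Lagrangian subspace. Lemma~\ref{lem:cubic} then gives $\mu_\alpha\in R_2+qR_1$.

Thus $\mathcal D$ and $\mathcal A$ both contain $\mathcal N$ and have the same parities. It follows that $\mathcal A=\mathcal D$ and
\[
  Z^4(X)\simeq R/(R_2+qR_1).
\]
The space $R/R_2$ has dimension $\binom{2g}{3}+1$. The subspace $(R_2+qR_1)/R_2=V^\vee\wedge\theta$ has dimension $2g$ by the uniqueness in Lemma~\ref{lem:cubic}.
\end{proof}

\begin{remark}
Diaz \cite[\S3]{Diaz} suggested as candidates for non-algebraic classes the extensions to $X$ of the Bocksteins of those elements of $\HH^3(U,\ZZ/2)$ that are non-zero in $\HH^3(A,\ZZ/2)$. By \eqref{eq:equivariant}, these are the classes $(0,m)$ whose parity has degree exactly three. In the cases of Theorem~\ref{thm:codim2}, the proof shows that such a class is algebraic if and only if the part of degree three of its parity is divisible by $\theta$. The candidates generate a subgroup of index two in $Z^4(X)$.
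\end{remark}

\begin{corollary}\label{cor:unramified}
If $g=3$, then $\HH^3_{\mathrm{nr}}(X,\ZZ/2)\simeq(\ZZ/2)^{15}$.
\end{corollary}

\begin{proof}
By \cite[Th\'eor\`eme~3.7]{CTV}, the group $\HH^3_{\mathrm{nr}}(X,\ZZ/2)$ is an extension of $Z^4(X)[2]$ by $\HH^3_{\mathrm{nr}}(X,\ZZ)/2$. The group $\HH^3_{\mathrm{nr}}(X,\ZZ)$ vanishes, because $\CH_0(X)_\QQ$ is supported on a surface; see \cite{BS} and \cite[proof of Corollary~3.3]{Diaz}. Now use Theorem~\ref{thm:codim2}.
\end{proof}

\section{Quadratic twists}\label{sec:twists}

Let $k=\CC(\!(t)\!)$ and $k'=\CC(\!(\sqrt t)\!)$. The absolute Galois group of $k$ is $\widehat\ZZ$, and the extension of degree $d$ is $k_d=\CC(\!(t^{1/d})\!)$. For a variety over $k$, cohomology means \'etale cohomology over $\kbar$ with coefficients in $\ZZ_2$. We omit Tate twists, since $k$ contains all roots of unity.

\subsection{Cycles on the twist}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
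A symmetric cycle is an integer combination of irreducible symmetric subvarieties $Z$ and of sums $Z+(-Z)$ with $Z\ne-Z$ irreducible. In both cases, let $\alpha$ be the class of the image in $X$ of the strict transform of $Z$. Since $A\setminus V\to U$ is \'etale, $z_\alpha$ is the class of $Z$ in the first case and of $Z+(-Z)$ in the second. So the class of a symmetric cycle is $z_\alpha$ for an algebraic class $\alpha$, and Proposition~\ref{prop:even} applies.

A cycle on $A^t$ is a cycle $Z$ on $A_{k'}$ that is invariant under the composition of $-1$ with the non-trivial automorphism of $k'/k$. Take its closure in $A\times\Spec\CC[\![\sqrt t]\!]$ and intersect with the special fiber. The automorphism of $k'/k$ acts trivially on the special fiber, so the resulting cycle on $A$ is symmetric. It has the same cohomology class as $Z$ \cite[\S20.3]{Fulton}, and we are in the previous case.
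\end{proof}

\begin{lemma}\label{lem:torsor}
Every torsor under $A^t$ over $k$ is trivial.
\end{lemma}

\begin{proof}
Let $N$ be the torsion subgroup of $A^t(\kbar)$. The quotient $A^t(\kbar)/N$ is uniquely divisible, so $\HH^1(k,N)$ surjects onto $\HH^1(k,A^t)$. A topological generator of the Galois group acts on $N$ by $-1$. Hence $\HH^1(k,N)=N/2N=0$.
\end{proof}

\subsection{The conic bundle}\label{sec:bundle}

Let $C\subset\PP^2$ be the quartic $F=0$ of Theorem~\ref{thm:conic} and let $J$ be its Jacobian. Following~\cite{BW}, we describe the threefold as a twist of a complex rational threefold.

Let $p\colon S\to\PP^2$ be the conic bundle $r's'=Fw^2$. It lies in the $\PP^2$-bundle with fiber coordinates $(r':s':w)$, where $r'/w$ and $s'/w$ take values in $\mathcal O(2)$. The threefold $S$ is smooth because $C$ is. The map $(r':w)$ extends to a morphism that exhibits $S$ as the blow-up of a $\PP^1$-bundle over $\PP^2$ along a copy of $C$. The exceptional divisor $\{r'=F=0\}$ defines a correspondence $\Xi\in\CH^2(S\times C)$. By the blow-up formula, $\Xi^*\colon\HH^1(C)\to\HH^3(S)$ is an isomorphism, and the cup product pairings satisfy
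\begin{equation}\label{eq:pairing}
  \langle\Xi^*a,\Xi^*b\rangle_S=-\langle a,b\rangle_C .
\end{equation}

Let $\sigma$ be the involution of $S$ that exchanges $r'$ and $s'$. The divisor $p^{-1}(C)$ is the sum of the exceptional divisor and its image under $\sigma$. So $\Xi^*+\sigma^*\Xi^*$ factors through $\HH^3(\PP^2)=0$, and $\sigma$ acts on $\HH^3(S)$ by $-1$.

Let $S^t$ be the twist of $S_k$ by $\sigma$ along $k'/k$. Setting $r'=r+s\sqrt t$ and $s'=r-s\sqrt t$ shows that $S^t$ is the conic bundle $r^2-ts^2=Fw^2$. It is a smooth projective model of the threefold in Theorem~\ref{thm:conic}. By the above, $\Xi^*$ gives a Galois equivariant isomorphism
\begin{equation}\label{eq:galois}
  \HH^1(J^t)\simeq\HH^3(S^t).
\end{equation}

\begin{lemma}\label{lem:evenform}
Let $B$ be a smooth projective curve over $k$, not necessarily geometrically connected, and let $W\in\CH^2(B\times S^t)$. Then there is an even integer $n$ such that $\langle W^*a,W^*b\rangle_B=n\langle a,b\rangle_{S^t}$ for all $a,b\in\HH^3(S^t)$.
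\end{lemma}

\begin{proof}
We may assume that $B$ is connected, so that it is geometrically connected over some $k_d$. Let $\overline B$ be one of its $d$ geometric components. The composition $\Xi\circ W$ is a divisor class on $\overline B\times C_{\kbar}$. It defines a homomorphism $f\colon\Jac(\overline B)\to J_{\kbar}$ that acts on $\HH^1$ as $W^*\Xi^*$. Compose $f$ with an Abel--Jacobi map and push forward the fundamental cycle of $\overline B$. By specialization to $\CC$ and Lemma~\ref{lem:hodge}, the resulting one-cycle has class $n_0\,\theta^2/2$ for an integer $n_0$.

Since $\theta^2/2$ is the class of $C$ in $J$, equation~\eqref{eq:pairing} gives $\langle W^*a,W^*b\rangle_{\overline B}=-n_0\langle a,b\rangle_{S^t}$. The Galois group acts on $\HH^3(S^t)$ through $\pm1$, so all $d$ components give the same form. Thus $n=-dn_0$, and we are done if $d$ is even.

Suppose $d$ is odd. Then $J^t_{k_d}$ is the twist of $J$ by the quadratic extension of $k_d\simeq k$, so Theorem~\ref{thm:even} and Lemma~\ref{lem:torsor} apply to it. By \eqref{eq:galois}, the action of $f$ on $\HH^1$ commutes with $\Gal(\kbar/k_d)$. Hence $f$ descends to a homomorphism $\Jac(B)\to J^t_{k_d}$ over $k_d$. Pushing out the Albanese torsor of $B$ along it gives a morphism from $B$ to a torsor under $J^t_{k_d}$, and this torsor is trivial. Therefore $n_0\,\theta^2/2$ is the class of a cycle on $J^t_{k_d}$ defined over $k_d$. By Theorem~\ref{thm:even}, $n_0$ is even.
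\end{proof}

\subsection{Decomposition of the diagonal}\label{sec:diagonal}

A smooth projective retract rational variety $Y$ over a field has a decomposition of the diagonal \cite[\S1]{CTP}. That is, there are a zero-cycle $o$ of degree one and a dense open set $Y^\circ\subset Y$ such that the diagonal and $Y\times o$ are rationally equivalent on $Y^\circ\times Y$. The next lemma is Voisin's argument~\cite{Voisin}, carried out over $k$.

\begin{lemma}\label{lem:voisin}
Let $Y$ be a smooth projective geometrically connected threefold over $k$ with a decomposition of the diagonal. Then there are smooth projective curves $B_\nu$ over $k$, cycles $W_\nu\in\CH^2(B_\nu\times Y)$ and integers $n_\nu$ such that
\[
  \langle a,b\rangle_Y=\sum_\nu n_\nu\langle W_\nu^*a,W_\nu^*b\rangle_{B_\nu}\qquad\text{for all }a,b\in\HH^3(Y).
\]
\end{lemma}

\begin{proof}
Choose a birational morphism $\psi\colon Y'\to Y$, with $Y'$ smooth and projective over $k$, such that the complement of $\psi^{-1}(Y^\circ)$ is a simple normal crossings divisor. Let $u_i\colon H_i\to Y'$ be its components. By the localization sequence, the graph of $\psi$ is rationally equivalent to $Y'\times o+\sum_i(u_i\times\mathrm{id})_*Z_i$ for certain $Z_i\in\CH^2(H_i\times Y)$.

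For $a\in\HH^3(Y)$ put $a_i=Z_i^*a\in\HH^1(H_i)$, and likewise for $b$. Then $\psi^*a=\sum_iu_{i*}a_i$. With $N_i$ the normal bundle of $H_i$, we get
\[
  \langle a,b\rangle_Y=\langle\psi^*a,\psi^*b\rangle_{Y'}
  =\sum_i\int_{H_i}c_1(N_i)\,a_ib_i+\sum_{i<j}\int_{H_i\cap H_j}(a_ib_j+a_jb_i).
\]
By Bertini's theorem, $c_1(N_i)$ is the difference of the classes of two smooth curves defined over $k$. So the first sum has the required form. For the second sum, use
\[
  a_ib_j+a_jb_i=(a_i+a_j)(b_i+b_j)-a_ib_i-a_jb_j
\]
and restrict the cycles $Z_i$ and $Z_j$ to $(H_i\cap H_j)\times Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conic}]
Over $k'$ the threefold $S^t$ is isomorphic to $S_{k'}$, which is rational. The surface $r^2=F(x,y,1)$ is an open subset of a complex del Pezzo surface of degree two, so it is rational over $k$. The conic bundle $S^t$ acquires the section $s=0$ after base change to this surface. Hence $S^t$ is unirational over $k$.

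Suppose $S^t$ were retract rational over $k$. By Lemmas~\ref{lem:voisin} and~\ref{lem:evenform}, the pairing on $\HH^3(S^t)$ would equal an even multiple of itself. This is impossible, since by \eqref{eq:pairing} it is a unimodular pairing on a free $\ZZ_2$-module of rank six.
\end{proof}

\end{document}
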